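\documentclass[11pt,letterpaper]{amsart}
\usepackage[left=2.2cm,tmargin=2.5cm,bmargin=2.5cm,right=2.2cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\res}[2]{\left(\frac{#1}{#2}\right)}
\DeclareMathOperator{\lc}{lc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\disc}{disc}

\title[Thin Groups over Function Fields]{The Prime Value and Local-Global Conjectures are False for Thin Groups over Function Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bourgain, Gamburd, and Sarnak conjecture that an entry of a Zariski dense subgroup of $\SL(2,\Z)$ is prime infinitely often unless a congruence prevents it. We disprove the analogous statement over $\F_q[t]$ for every $q$. We construct a finitely generated group which surjects onto $\SL(2)$ modulo every squarefree polynomial, and whose upper left entry always has an even number of prime factors. For odd $q$ the cause is a quadratic reciprocity invariant of the orbit, which no periodic correction of the Conrad-Conrad-Gross type can detect. A second invariant disproves the analogue of the Local-Global Conjecture for thin groups when $q\equiv 1 \bmod 4$ and $q>5$.
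\end{abstract}

\maketitle

\section{Introduction}

The affine sieve was introduced by Bourgain, Gamburd, and Sarnak to look for primes in orbits of matrix groups \cite{BGS}. In the general form due to Salehi Golsefidy and Sarnak, it finds values of a polynomial with a bounded number of prime factors \cite{SGS}. The guiding conjecture of the subject, \cite[Conjecture 1.4]{BGS}, predicts that for simply connected groups one can go all the way to primes. Its first case concerns a single matrix entry: if $\Gamma\subset \SL(2,\Z)$ is Zariski dense, then the upper left entry should be prime, up to sign, on a Zariski dense subset of $\Gamma$. No congruence can stand in the way, because the identity matrix has entry $1$. We call this statement the Prime Value Conjecture. Bourgain and Kontorovich find infinitely many prime entries in groups of large critical exponent \cite{BK}. Further cases of the general conjecture, for arithmetic groups, are proven in \cite{NevoSarnak, HoreshNevo}.

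When an orbit is large, one expects more. An integer is called admissible if it occurs as a first coordinate in the orbit modulo every integer. Suppose that the number of orbit vectors of size at most $X$ grows like $X^{2\delta}$ with $\delta>1/2$. The Local-Global Conjecture predicts that all sufficiently large admissible integers occur; see \cite{BK, Kontorovich}. Haag, Kertzer, Rickards, and Stange discovered that quadratic reciprocity contradicts the corresponding prediction for Apollonian packings \cite{HKRS}. Rickards and Stange then found such obstructions for semigroups in $\SL(2,\Z)$ \cite{RickardsStange}. These obstructions exclude sparse families such as the squares, and they leave the primes alone.

In this article we study both conjectures with $\Z$ replaced by $\F_q[t]$, where $q$ is a power of a prime $p$. The conjectures were posed over $\Z$, and we prove nothing about that case. Over $\F_q[t]$, we find that a reciprocity obstruction can exclude every prime.

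Some care is needed in transcribing the Prime Value Conjecture, since two sources of failure are already understood. The first is a failure of strong approximation or of squarefreeness. For example, all entries in $\SL(2,\F_q[t^p])$ are $p$th powers. It is therefore reasonable to ask that the group surject onto $\SL(2)$ modulo every squarefree polynomial, these being the moduli that a sieve uses, and that the entry take squarefree values. The second source was found by Swan \cite{Swan} and explained by Conrad, Conrad, and Gross \cite{CCG}. For a polynomial $F$ in one variable $x^p$, the M\"obius function $\mu(F(a))$ can be biased. In odd characteristic it is periodic: for $a$ of large degree, it depends only on $a$ modulo a fixed polynomial, on $\deg a \bmod 4$, and on the leading coefficient of $a$. This leads to a computable correction factor in the Bateman-Horn conjecture. One might hope that the Prime Value Conjecture holds once these effects are taken into account. Our main result is that it does not.

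\begin{theorem} \label{Main}
For every prime power $q$, there is a finitely generated Zariski dense subgroup $\Gamma\subset\SL(2,\F_q[t])$ with the following properties.
\begin{enumerate}
\item The group $\Gamma$ surjects onto $\SL(2,\F_q[t]/M)$ for every squarefree $M$.
\item The upper left entry of every element of $\Gamma$ is squarefree, with an even number of irreducible factors.
\end{enumerate}
In particular, this entry is never irreducible.
\end{theorem}

We illustrate the construction for odd $q$. Put $s=t^p$, and consider the group generated by
\[
\begin{pmatrix} 1 & x \\ 0 & 1\end{pmatrix}, \qquad \begin{pmatrix} 1 & 0 \\ x & 1\end{pmatrix},
\]
where $x$ runs over a space of polynomials in $s$ whose degrees are large multiples of $4$. The first column $(a,c)$ of a matrix in this group is obtained from $(1,0)$ by alternately adding a multiple of one coordinate to the other. All degrees stay even, so quadratic reciprocity reads $\res{a}{c}=\res{c}{a}$, and the Jacobi symbol never changes from its initial value $1$. Now conjugate the group by the translation by $\tau=t+s^4$. The upper left entry becomes $f=a+\tau c$, whose derivative with respect to $t$ is $c$. Pellet's formula expresses $\mu(f)$ through the resultant of $f$ and its derivative, and this gives
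\[
\mu(a+\tau c)=\res{a}{c}.
\]
Thus the quadratic invariant of the orbit is the parity of the number of prime factors. The column $(1,s^8)$ gives the trinomial $t^{12p}+t^{8p+1}+1$, which accordingly has an even number of factors over $\F_q$.

The traces of $\Gamma$ lie in $\F_q[t^p]$, so $\Gamma$ does not surject modulo squares of primes. We can move this inseparability from the group to the polynomial. Then the group has no modular restrictions at all, and we can make precise the statement that the obstruction is not periodic.

\begin{theorem} \label{Dense}
Let $q$ be odd, and let $F(x,y)=x^p+(t+t^{4p})y^p$. There is a finitely generated subgroup $\Lambda\subset\SL(2,\F_q[t])$ with the following properties.
\begin{enumerate}
\item The group $\Lambda$ surjects onto $\SL(2,\F_q[t]/M)$ for every $M\neq 0$.
\item If $\gamma\in\Lambda$ has first column $(a,c)$, then $\mu(F(a,c))=1$.
\item Fix such a $\gamma$ with $c\neq 0$, a polynomial $M\neq 0$, and an integer $k\geq 1$. For every sufficiently large multiple $N$ of $4$, there is a matrix $\gamma^*\in\SL(2,\F_q[t])$ with $\gamma^*\equiv\gamma \bmod M$, whose first column $(a^*,c^*)$ satisfies
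\[
\frac{a^*}{a},\ \frac{c^*}{c}\in t^N\left(1+t^{-k}\F_q[[t^{-1}]]\right), \qquad \mu(F(a^*,c^*))=-1.
\]
\end{enumerate}
\end{theorem}

The polynomial $F$ is irreducible over $\F_q(t)$. Part (3) says that congruences, degrees modulo a fixed integer, and finitely many leading coefficients cannot distinguish the elements of $\Lambda$ from matrices of the opposite parity.

Our counterexample to the Local-Global Conjecture involves no inseparability. It is an orbit of a group, whereas the examples over $\Z$ in \cite{RickardsStange} are orbits of semigroups.

\begin{theorem} \label{Squares}
Suppose that $q\equiv 1 \bmod 4$ and $q>5$. There is a finitely generated subgroup $\Delta\subset\SL(2,\F_q[t])$ and a vector $w\in\F_q[t]^2$ with coprime coordinates, with the following properties.
\begin{enumerate}
\item The group $\Delta$ surjects onto $\SL(2,\F_q[t]/M)$ for every $M\neq 0$, so every polynomial is admissible.
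\item For every $k\geq 2$, the orbit $\Delta w$ contains at least $\frac14(2q-2)^k$ vectors with coordinates of degree at most $k+1$.
\item No first coordinate in $\Delta w$ is a square.
\end{enumerate}
\end{theorem}

Since $2q-2>q$, part (2) is the condition $\delta>1/2$. All three groups are thin: they have infinite index because $\SL(2,\F_q[t])$ is not finitely generated \cite{Nagao}.

Several ingredients come from earlier work. The use of the residue symbol of a column as an invariant of a matrix group goes back to Kubota \cite{Kubota}. Following such a symbol along an orbit in order to exclude values is the method of \cite{HKRS, RickardsStange}. Turning $\mu$ into a Jacobi symbol by controlling the derivative is the method of \cite{CCG}, and it is central to the work of Sawin and Shusterman on twin primes \cite{SawinShusterman}. The step we add is to make these two symbols coincide on a Zariski dense group.

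Section 2 fixes notation and states the results we quote. Sections 3, 4, and 5 treat primes in odd characteristic, primes in characteristic two, and squares. Each section first determines the reductions of the group, then computes an invariant along the orbit, and ends with the obstruction. In characteristic two reciprocity is not needed, and the parity comes from a discriminant calculation like Swan's.

Some questions remain. We do not know whether primes can be obstructed when the group surjects modulo every $M$ and the polynomial is also geometrically reduced. We do not know whether Theorem \ref{Squares} holds for $q\equiv 3 \bmod 4$. Our proof needs a sign attached to $x$ to agree with the sign attached to $-x$, so that a generator and its inverse both preserve the invariant, and this uses the fact that $-1$ is a square.

\section{Background and Notation}

We write $\lc(f)$ for the leading coefficient of a nonzero polynomial $f$. The M\"obius function $\mu(f)$ is $(-1)^r$ if $f$ is a constant times a product of $r$ distinct monic irreducibles, and is $0$ otherwise. Products over the roots of a polynomial are taken in an algebraic closure, with multiplicity. If $f$ and $g$ have degrees $n$ and $m$, then the two expressions for their resultant give
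\begin{equation} \label{Resultant}
\lc(f)^m\prod_{f(x)=0}g(x)=(-1)^{nm}\lc(g)^n\prod_{g(y)=0}f(y).
\end{equation}
The discriminant of the monic polynomial $f/\lc(f)$ is
\begin{equation} \label{Disc}
\disc(f)=(-1)^{n(n-1)/2}\lc(f)^{-n}\prod_{f(x)=0}f'(x).
\end{equation}

Suppose that $q$ is odd, and let $\eta$ be the quadratic character of $\F_q^*$. For coprime nonzero polynomials $a$, $c$, the \emph{Jacobi symbol} is
\[
\res{a}{c}=\eta\Big(\prod_{c(z)=0}a(z)\Big).
\]
It is multiplicative in both arguments and depends only on $a \bmod c$. For irreducible $c$, it is the quadratic character of the residue field. Equation \eqref{Resultant} gives the reciprocity law
\begin{equation} \label{Reciprocity}
\res{a}{c}=\res{c}{a}\,\eta(-1)^{\deg a\deg c}\,\eta(\lc a)^{\deg c}\,\eta(\lc c)^{\deg a}.
\end{equation}

The link between discriminants and factorization is the following theorem of Pellet, Stickelberger, and Swan; see \cite{Swan}.

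\begin{proposition} \label{Pellet}
Let $f\in\F_q[t]$ be squarefree of degree $n\geq 1$. If $q$ is odd, then $\mu(f)=(-1)^n\eta(\disc f)$. If $q$ is even, let $W$ be the ring of integers of the unramified extension of $\Q_2$ with residue field $\F_q$, and let $\tilde f\in W[t]$ be a lift of $f$ of degree $n$. Then $\mu(f)=(-1)^n$ if and only if $\disc \tilde f$ is a square in $W$.
\end{proposition}

We let $B=\F_q[s]$ be a polynomial ring. In later sections $s$ will be a power of $t$, and the degree of an element of $B$ always means its degree in $s$. We use this special case of Pink's strong approximation theorem \cite[Theorem 0.2]{Pink}.

\begin{proposition} \label{Pink}
Let $q$ be odd, and let $\Lambda\subset\SL(2,B)$ be finitely generated and Zariski dense. Suppose that the elements $\tr(\gamma)^2$, $\gamma\in\Lambda$, generate the field $\F_q(s)$. Then the closure of $\Lambda$ in $\varprojlim_M \SL(2,B/M)$ is open.
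\end{proposition}

We also need two standard analytic facts. The first is Hayes's form of Dirichlet's theorem \cite{Hayes}: given $M\neq 0$ and $k\geq 1$, for all large $N$ there is an irreducible $P\in B$ with $P\equiv 1 \bmod M$ and $\deg(P-s^N)<N-k$. The second is the P\'olya-Vinogradov inequality: in a field with $Q$ elements, the sum of a nontrivial multiplicative character over a coset of an additive subgroup has absolute value at most $\sqrt Q$.

We now define our groups. Write
\[
u(x)=\begin{pmatrix} 1 & x \\ 0 & 1\end{pmatrix}, \qquad v(x)=\begin{pmatrix} 1 & 0 \\ x & 1\end{pmatrix}.
\]
A \emph{digit space} is a finite-dimensional $\F_q$-subspace $V\subset B$ which contains
\[
x_1=s^8, \qquad x_2=s^{12}, \qquad x_3=s^{16}+s^9,
\]
and in which every nonzero element has degree at least $8$ and divisible by $4$. The span of $x_1,x_2,x_3$ is an example. Let $\Lambda(V)$ be the group generated by the finitely many matrices $u(x)$ and $v(x)$ with $x\in V$. We record the identities
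\begin{equation} \label{Trace}
\tr\big(u(x)v(y)\big)=2+xy, \qquad s=\frac{x_3}{x_1}-\left(\frac{x_2}{x_1}\right)^2.
\end{equation}

\begin{lemma} \label{Enlarge}
Given a digit space $V$ and $M\neq 0$, there is a digit space $V^*\supset V$ such that $\Lambda(V^*)$ surjects onto $\SL(2,B/M)$.
\end{lemma}
\begin{proof}
Adjoin to $V$ the polynomials $s^i+Ms^{k_i}$ for $0\leq i<\deg M$. Choose the $k_i$ so that their degrees are distinct multiples of $4$ which exceed all degrees in $V$. The resulting space $V^*$ is a digit space and surjects onto $B/M$. Elementary matrices generate $\SL(2)$ over a finite commutative ring.
\end{proof}

Call a pair $(a,c)$ \emph{separated} if $a,c\in B$ are nonzero and coprime, and their degrees are multiples of $4$ which differ by at least $8$. A \emph{reduced word} is a product in which factors $u(x)$ and $v(x)$, with $0\neq x\in V$, alternate.

\begin{lemma} \label{Orbit}
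Apply a reduced word whose rightmost factor is of type $v$ to the column $(1,0)$, one factor at a time. Then every column obtained is separated. Consequently the first column of an element of $\Lambda(V)$ is either $(1,0)$ or separated, and $\Lambda(V)$ is Zariski dense.
\end{lemma}
\begin{proof}
The first step gives $(1,x)$. If $\deg c>\deg a$, then $u(x)$ replaces $a$ with $a+xc$, of degree $\deg x+\deg c$. If $\deg a>\deg c$, then $v(x)$ replaces $c$ with $c+xa$, of degree $\deg x+\deg a$. The two cases alternate, which proves the first claim. The second follows because $u(x)$ fixes $(1,0)$.

In particular, no nonempty reduced word is the identity. So $\Lambda(V)$ is the free product $V*V$ and contains a nonabelian free group. Every proper algebraic subgroup of $\SL(2)$ is virtually solvable, so $\Lambda(V)$ is Zariski dense.
\end{proof}

\section{Prime Values in Odd Characteristic}

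Throughout this section, $q$ is odd. We start by removing all modular restrictions.

\begin{proposition} \label{OddMod}
There is a digit space $V$ such that $\Lambda(V)$ surjects onto $\SL(2,B/M)$ for every $M\neq 0$.
\end{proposition}
\begin{proof}
Begin with any digit space $V_0$. By Equation \eqref{Trace}, the field generated by the squared traces of $\Lambda(V_0)$ contains
\[
(2+xy)^2-(2-xy)^2=8xy
\]
for all $x,y\in V_0$. It therefore contains every ratio $x/x_1$, and hence both $\F_q$ and $s$. By Lemma \ref{Orbit} and Proposition \ref{Pink}, the closure of $\Lambda(V_0)$ contains the principal congruence subgroup of some level $M_0$. Use Lemma \ref{Enlarge} to find $V\supset V_0$ such that $\Lambda(V)$ surjects modulo $M_0$. The closure of $\Lambda(V)$ is then the whole group.
\end{proof}

Next we follow the Jacobi symbol along the orbit.

\begin{proposition} \label{OddInvariant}
If $(a,c)\neq(1,0)$ is the first column of an element of $\Lambda(V)$, then $\res{a}{c}=1$.
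\end{proposition}
\begin{proof}
We use induction on the length of the word in Lemma \ref{Orbit}. At the first step, $\res{1}{x}=1$. A factor $u(x)$ does not change the symbol, since it does not change $a\bmod c$. For a factor $v(x)$, the polynomials $a$, $c$, and $c+xa$ all have even degree, so every sign in Equation \eqref{Reciprocity} is $1$. Thus
\[
\res{a}{c+xa}=\res{c+xa}{a}=\res{c}{a}=\res{a}{c}. \qedhere
\]
\end{proof}

We now set $s=t^p$, so that $B\subset\F_q[t]$, and we set $\tau=t+s^4$. In the next proposition, the M\"obius function is computed in $\F_q[t]$ and the Jacobi symbol is computed in $B$.

\begin{proposition} \label{OddMobius}
If $(a,c)$ is separated, then $\mu(a+\tau c)=\res{a}{c}$.
\end{proposition}
\begin{proof}
Put $b=a+s^4c$, and let $n=\deg b$ and $m=\deg c$. If $\deg a\geq m+8$, then $n=\deg a$. If $\deg a\leq m-8$, then $n=m+4$. In both cases $n>m$, and $n$ and $m$ are multiples of $4$. We have
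\[
f=a+\tau c=b(t^p)+t\,c(t^p), \qquad f'=c(t^p).
\]
Since $b$ and $c$ are coprime, so are $f$ and $f'$. Thus $f$ is squarefree. Its degree in $t$ is $pn$, because $pm+1<pn$.

The degrees of $f$ and $f'$ are multiples of $4$. Therefore the signs in Equations \eqref{Resultant} and \eqref{Disc} are $1$, and the leading coefficients appear to even powers. Proposition \ref{Pellet} gives
\[
\mu(f)=\eta\Big(\prod_{f(x)=0}f'(x)\Big)=\eta\Big(\prod_{c(y^p)=0}f(y)\Big).
\]
Each root $z$ of $c$ gives a root $y=z^{1/p}$ of $c(t^p)$ with $p$ times the multiplicity, and $f(y)=b(z)=a(z)$. So the right side equals $\res{a}{c}^p=\res{a}{c}$.
\end{proof}

The following lemma passes from $B$ to $\F_q[t]$. It holds in every characteristic.

\begin{lemma} \label{Transfer}
Suppose that $s=t^{p^j}$ for some $j\geq 1$, and that $\Lambda\subset\SL(2,B)$ surjects modulo every squarefree element of $B$. Then $\Lambda$ surjects onto $\SL(2,\F_q[t]/M)$ for every squarefree $M\in\F_q[t]$.
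\end{lemma}
\begin{proof}
The ring $\F_q[t]/M$ is a product of finite fields, so $t\equiv t^{p^i} \bmod M$ for some $i\geq j$. Hence $B$ surjects onto this ring. The ring is reduced, so the kernel is generated by a squarefree element of $B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main} for odd $q$]
Take $V$ as in Proposition \ref{OddMod}, and let
\begin{equation} \label{Gamma}
\Gamma=u(\tau)\,\Lambda(V)\,u(-\tau).
\end{equation}
This group is finitely generated, and it is Zariski dense by Lemma \ref{Orbit}. Part (1) follows from Lemma \ref{Transfer}, since we have conjugated by an element of $\SL(2,\F_q[t])$. If $\gamma\in\Lambda(V)$ has first column $(a,c)$, then the upper left entry of its conjugate is $a+\tau c$. This entry is $1$ if $(a,c)=(1,0)$. Otherwise its M\"obius function is $1$ by Lemma \ref{Orbit} and Propositions \ref{OddInvariant} and \ref{OddMobius}.
\end{proof}

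It remains to show that the symbol cannot be read off from local information.

\begin{proposition} \label{NotPeriodic}
Let $(a,c)$ be separated, let $0\neq M\in B$, and let $k\geq 1$. For every sufficiently large multiple $N$ of $4$, there is a separated pair $(a^*,c^*)\equiv(a,c) \bmod M$ such that
\[
\frac{a^*}{a},\ \frac{c^*}{c}\in s^N\left(1+s^{-k}\F_q[[s^{-1}]]\right), \qquad \res{a^*}{c^*}=-\res{a}{c}.
\]
\end{proposition}
\begin{proof}
By Hayes's theorem, choose an irreducible $P\equiv 1 \bmod M$ with $\deg(P-s^N)<N-k$, and put $c^*=cP$. For large $N$, $P$ does not divide $Mc$. Let $S$ be the set of $a^*\in B$ with
\[
a^*\equiv a \bmod Mc, \qquad \deg(a^*-as^N)<N-k.
\]
This is a coset of an additive group of order $q^{N-k-\deg(Mc)}$, and it maps injectively to $B/P$. At most one of its elements is divisible by $P$. By the P\'olya-Vinogradov inequality, the sum of $\res{a^*}{P}$ over the other elements has absolute value at most $q^{N/2}$. So for large $N$, some $a^*\in S$ has $\res{a^*}{P}=-1$. It is coprime to $cP$, and
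\[
\res{a^*}{c^*}=\res{a^*}{c}\res{a^*}{P}=-\res{a}{c}.
\]
Both degrees have increased by $N$, so the new pair is separated.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Dense}]
The map $\phi(g)=g^p$ is a ring isomorphism $\F_q[t]\to B$. It sends $t$ to $s$ and preserves degrees, and
\[
F(a,c)=\phi(a)+\tau\phi(c).
\]
Let $\Lambda=\phi^{-1}(\Lambda(V))$, with $V$ as in Proposition \ref{OddMod}. That proposition gives part (1), and Propositions \ref{OddInvariant} and \ref{OddMobius} give part (2).

For part (3), Propositions \ref{NotPeriodic} and \ref{OddMobius} supply the column $(a^*,c^*)$. Complete it to any matrix $\gamma_0\in\SL(2,\F_q[t])$. The first columns of $\gamma$ and $\gamma_0$ agree modulo $M$, so $\gamma\equiv\gamma_0u(x) \bmod M$ for some $x$. Take $\gamma^*=\gamma_0u(x)$.
\end{proof}

\section{Prime Values in Characteristic Two}

In this section, $q$ is even. We determine the reductions of the group directly, using Dickson's classification \cite[Chapter XII]{Dickson}. If $k$ is a finite field of characteristic $2$, then a subgroup of $\SL(2,k)$ fixes a line in $k^2$, or is cyclic of odd order, or is dihedral of twice odd order, or is conjugate to $\SL(2,k_0)$ for a subfield $k_0$. We also use the classical facts that for $|k|\geq 4$, the group $\SL(2,k)$ is simple, and each of its automorphisms is an inner automorphism composed with a field automorphism.

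\begin{proposition} \label{EvenMod}
There is a digit space $V$ such that $\Lambda(V)$ surjects onto $\SL(2,B/M)$ for every squarefree $M$.
\end{proposition}

Using Lemma \ref{Enlarge}, fix $V$ such that $\Lambda(V)$ surjects modulo $s^q-s$. Two lemmas handle the remaining primes.

\begin{lemma} \label{EvenOne}
If $P$ is irreducible of degree at least $2$, then $\Lambda(V)$ surjects onto $\SL(2,B/P)$.
\end{lemma}
\begin{proof}
Put $k=B/P$, and note that $x_1\neq 0$ in $k$. By Equation \eqref{Trace}, the ratios $x/x_1$ with $x\in V$ generate the field $k$. Since $k\neq\F_q$, the image of $V$ in $k$ has dimension at least $2$ over $\F_q$. So the image of $\Lambda(V)$ has order divisible by $4$. It fixes no line, because it contains $u(x_1)$ and $v(x_1)$. By Dickson's classification it is conjugate to some $\SL(2,k_0)$. Then $k_0$ contains the traces $xy$ for $x,y\in V$, and so it contains the ratios $x/x_1$. Thus $k_0=k$.
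\end{proof}

\begin{lemma} \label{EvenTwo}
If $P_1$, $P_2$ are distinct monic irreducibles of degree at least $2$, then $\Lambda(V)$ surjects onto $\SL(2,B/P_1)\times\SL(2,B/P_2)$.
\end{lemma}
\begin{proof}
If not, then by Lemma \ref{EvenOne} and Goursat's lemma, the image is the graph of an isomorphism between the two simple factors. So there is a field isomorphism $\sigma\colon B/P_1\to B/P_2$ which sends $\tr\gamma \bmod P_1$ to $\tr\gamma \bmod P_2$ for all $\gamma\in\Lambda(V)$. By Equation \eqref{Trace}, $\sigma$ matches the two reductions of each product $xy$, and hence of each ratio $x/x_1$. It therefore fixes $\F_q$ and sends $s$ to $s$. This forces $P_1=P_2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{EvenMod}]
We may assume that $M=(s^q-s)P_1\cdots P_r$, where the $P_i$ are distinct monic irreducibles of degree at least $2$. A subgroup of a product of nonabelian finite simple groups which surjects onto each factor and each pair of factors is the whole product. By Lemmas \ref{EvenOne} and \ref{EvenTwo}, $\Lambda(V)$ surjects onto $G_1=\prod_i\SL(2,B/P_i)$. It also surjects onto $G_2=\SL(2,B/(s^q-s))=\SL(2,\F_q)^q$.

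Every simple quotient of $G_1$ has order greater than $|\SL(2,\F_q)|$, so it is not a composition factor of $G_2$. Thus $G_1$ and $G_2$ have no nontrivial common quotient, and Goursat's lemma shows that $\Lambda(V)$ surjects onto $G_1\times G_2$.
\end{proof}

We now set $s=t^8$ and $\tau=t+s^4$.

\begin{proposition} \label{EvenMobius}
If $(a,c)$ is separated, then $\mu(a+\tau c)=1$.
\end{proposition}
\begin{proof}
As in Proposition \ref{OddMobius}, put $b=a+s^4c$, so that $n=\deg b$ exceeds $m=\deg c$. The polynomial $f=a+\tau c=b(t^8)+t\,c(t^8)$ has degree $8n$ in $t$. It is squarefree, because $f'=c(t^8)$.

Lift $b$ and $c$ to polynomials $\tilde b$ and $\tilde c$ over $W$ of the same degrees, with leading coefficients $\alpha$ and $\beta$. Put $\tilde f=\tilde b(t^8)+t\,\tilde c(t^8)$. Then $\tilde f'\equiv\tilde c(t^8) \bmod 8$. A product over the roots of $\tilde f$ is a norm from the free $W$-algebra $W[t]/(\tilde f)$, so it respects this congruence. Equations \eqref{Disc} and \eqref{Resultant} give
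\[
\disc\tilde f\equiv\alpha^{-8n}\prod_{\tilde f(x)=0}\tilde c(x^8)=\alpha^{-8n-8m}\beta^{8n}\Big(\prod_{\tilde c(z)=0}\tilde b(z)\Big)^8 \pmod 8.
\]
The right side is the square of a unit of $W$, and every element of $1+8W$ is a square. So $\disc\tilde f$ is a square, and Proposition \ref{Pellet} gives $\mu(f)=(-1)^{8n}=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main} for even $q$]
Take $V$ as in Proposition \ref{EvenMod}, and define $\Gamma$ by Equation \eqref{Gamma}. It is finitely generated, and it is Zariski dense by Lemma \ref{Orbit}. Part (1) follows from Lemma \ref{Transfer}. Part (2) follows from Lemma \ref{Orbit} and Proposition \ref{EvenMobius}.
\end{proof}

\section{Square Values}

In this section $q\equiv 1 \bmod 4$, $q>5$, and $s=t$. Fix a digit space $V$ as in Proposition \ref{OddMod}. To obtain a large orbit we must add generators of odd degree, and then the signs in Equation \eqref{Reciprocity} no longer vanish. We keep track of them with the function
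\[
\omega(x)=\eta(\lc x)^{\deg x},
\]
which plays the role of the Weil index at the infinite place \cite{Weil}.

There are $(q-5)/4>0$ elements $\rho\in\F_q$ such that $\rho$ and $\rho-1$ are both nonzero squares. Fix one, and let $C=\{0,1,\rho\}$. Since $-1$ is a square, the difference of any two elements of $C$ is a square. For $z\in\F_q$, set $T_z(x)=v(z)u(x)v(-z)$. These matrices satisfy $T_z(x)T_z(y)=T_z(x+y)$, and they act on columns by
\begin{equation} \label{Action}
T_z(x)(a,c)=(a+xe,\ c+zxe), \qquad \text{where } e=c-za.
\end{equation}

For $\lambda,\nu\in C$, a \emph{step} from $\lambda$ to $\nu$ is a matrix $T_z(x)$ with $z\in\F_q$ and $x\in(\nu-\lambda)t+V$. Let $\Delta$ be the set of products of steps along walks in $C$ which begin and end at $0$, with the first step on the right. The inverse of a step is a step in the opposite direction, so $\Delta$ is a group. It is generated by the finitely many matrices
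\[
T_0(-\nu t)\,T_z(x)\,T_0(\lambda t), \qquad \lambda,\nu\in C,\quad z\in\F_q,\quad x\in(\nu-\lambda)t+V.
\]
Finally, fix a nonsquare $\epsilon\in\F_q^*$, and let $w=(\epsilon,t)$.

\begin{proposition} \label{SquareMod}
The group $\Delta$ surjects onto $\SL(2,\F_q[t]/M)$ for every $M\neq 0$, and every polynomial is admissible for $\Delta w$.
\end{proposition}
\begin{proof}
For $x\in V$, the group $\Delta$ contains
\[
T_0(x)=u(1)u(x)u(-1), \qquad T_1(x)=u(1)v(-x)u(-1).
\]
So it contains $u(1)\Lambda(V)u(-1)$, and Proposition \ref{OddMod} applies. It follows that modulo $M$, the orbit of $w$ contains $(f,1)$ for every $f$.
\end{proof}

\begin{lemma} \label{SquareWords}
Every element of $\Delta$ other than the identity has the form $T_{z_k}(y_k)\cdots T_{z_1}(y_1)$, where $z_i\neq z_{i+1}$, each $y_i$ is nonconstant, and $\omega(y_i)=1$.
\end{lemma}
\begin{proof}
Write the element using a closed walk with as few steps as possible. Two consecutive steps with the same $z$ would combine into one step. A step with $x=0$ has $\lambda=\nu$, so it could be deleted. Hence neither occurs. A nonzero element of $(\nu-\lambda)t+V$ either has positive even degree or equals $(\nu-\lambda)t$, with $\nu-\lambda$ a nonzero square. In both cases $\omega=1$.
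\end{proof}

We say that a column $(a,c)$ has \emph{slope} $z\in\F_q$ if $\deg(c-za)<\deg a$. A column has at most one slope. For coprime nonzero $a$ and $c$, define
\[
\chi(a,c)=\res{c}{a}\omega(a).
\]

\begin{lemma} \label{SquareStep}
Let $a$, $c$ be coprime and nonzero. Let $z\in\F_q$, and suppose that $e=c-za$ satisfies $\deg e\geq\deg a$. Let $x$ be nonconstant with $\omega(x)=1$, and put $(a^*,c^*)=T_z(x)(a,c)$. Then $(a^*,c^*)$ has slope $z$, $\deg a^*=\deg x+\deg e$, and
\[
\chi(a^*,c^*)=\res{a}{e}\omega(e).
\]
If $\deg e=\deg a$, then $\chi(a^*,c^*)=\chi(a,c)$.
\end{lemma}
\begin{proof}
Let $d=\deg x$, $m=\deg e$, $\xi=\eta(\lc x)$, and $\beta=\eta(\lc e)$. By Equation \eqref{Action}, $a^*=a+xe$ and $c^*-za^*=e$. So $a^*$ has degree $d+m$, $\eta(\lc a^*)=\xi\beta$, $c^*\neq 0$, and the slope is $z$. Since $\eta(-1)=1$, Equation \eqref{Reciprocity} gives
\[
\res{c^*}{a^*}=\res{e}{a^*}=\res{a^*}{e}(\xi\beta)^m\beta^{d+m}=\res{a}{e}\xi^m\beta^d.
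\]
Multiplying by $\omega(a^*)=(\xi\beta)^{d+m}$, we find
\[
\chi(a^*,c^*)=\res{a}{e}\xi^d\beta^m=\res{a}{e}\omega(x)\omega(e)=\res{a}{e}\omega(e).
\]
If $\deg a=m$, then a second application of Equation \eqref{Reciprocity} gives
\[
\res{a}{e}\omega(e)=\res{e}{a}\omega(a)=\res{c}{a}\omega(a). \qedhere
\]
\end{proof}

\begin{proposition} \label{SquareInvariant}
For a word as in Lemma \ref{SquareWords}, the column $(a,c)=T_{z_k}(y_k)\cdots T_{z_1}(y_1)w$ has slope $z_k$, and
\[
\deg a=1+\deg y_1+\cdots+\deg y_k, \qquad \chi(a,c)=-1.
\]
\end{proposition}
\begin{proof}
At the first step, $e=t-z_1\epsilon$ is monic of degree $1$. Lemma \ref{SquareStep} gives the slope and the degree, and it gives $\chi=\res{\epsilon}{e}=\eta(\epsilon)=-1$. At each later step, the current column has slope $z_i\neq z_{i+1}$. So $e=c-z_{i+1}a$ has the same degree as $a$, and the last case of Lemma \ref{SquareStep} applies.
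\end{proof}

\begin{proof}[Proof of Theorem \ref{Squares}]
Part (1) is Proposition \ref{SquareMod}.

For part (2), consider closed walks $0=\lambda_0,\lambda_1,\dots,\lambda_k=0$ in $C$ with $\lambda_i\neq\lambda_{i-1}$. For $k\geq 2$, there are
\[
\frac{2^k+2(-1)^k}{3}\geq\frac{2^k}{4}
\]
of them. Put $y_i=(\lambda_i-\lambda_{i-1})t$, and choose $z_1,\dots,z_k$ with consecutive terms distinct, in $q(q-1)^{k-1}$ ways. By Proposition \ref{SquareInvariant}, each choice gives a column $(a,c)\in\Delta w$ with $\deg c\leq\deg a=k+1$.

The column determines the choice. Indeed, $z_k$ is its slope. By Equation \eqref{Action}, the coefficient of $t$ in $y_k$ is $\lc(a)/\lc(c-z_ka)$. We can therefore undo the last step and continue by induction. This gives at least $\frac14(2q-2)^k$ distinct columns.

For part (3), the first coordinate $\epsilon$ of $w$ is not a square. Every other column $(a,c)$ in the orbit has $a\neq 0$ and $\chi(a,c)=-1$, by Lemma \ref{SquareWords} and Proposition \ref{SquareInvariant}. If $a=g^2$, then $\deg a$ is even, so $\omega(a)=1$ and
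\[
\chi(a,c)=\res{c}{g}^2=1.
\]
This contradiction completes the proof.
\end{proof}

\end{document}
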